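# The generic rank of n×⋯×n tensors, and secant varieties at the critical rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the dimensions of all secant varieties of $(\mathbb P^{n-1})^k$, and hence the generic rank of complex $n\times\cdots\times n$ tensors, for all $n$ and $k$. For every $k\ge3$, we prove the Abo–Ottaviani–Peterson conjecture for a set of $k$-factor formats of density one. We also prove the Arrondo–Bernardi conjecture for all but finitely many Chow varieties, and the Baur–Draisma–de Graaf conjecture for all but finitely many Grassmannians $\mathrm{Gr}(k,n)$ with $4\le k\le n/2$.

## 1. Introduction

We work over $\mathbb C$. Let $X\subset\mathbb P(V)$ be an irreducible variety, and put $N=\dim V$ and $D=\dim X+1$. The variety $X$ is *nondefective* if its secant varieties satisfy $\dim\sigma_s(X)=\min(sD,N)-1$ for all $s$. In that case the generic rank is $\lceil N/D\rceil$. It suffices to check the two *critical values* $s=\lfloor N/D\rfloor$ and $s=\lceil N/D\rceil$.

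Alexander and Hirschowitz [AH] classified the defective Veronese varieties. Three analogues have remained open.

* **Tensors** [AOP]. The Segre variety of format $(n_1,\dots,n_k)$, $k\ge3$, should be nondefective, apart from the unbalanced formats and the formats $(3,4,4)$, $(2,2,n,n)$, and $(3,n,n)$ with $n$ odd.
* **Grassmannians** [BDG]. For $3\le k\le n/2$, $\mathrm{Gr}(k,n)$ should be nondefective unless $(k,n)=(3,7),(3,9),(4,8)$.
* **Chow varieties** [AB]. For $d\ge3$, the variety $\mathrm{Ch}_{d,n}$ of products of $d$ linear forms in $n+1$ variables should be nondefective.

### Previous results

For $(\mathbb P^{n-1})^k$, the case $k=3$ is due to Strassen [St] and Lickteig [Li], and the case $n=2$ to Catalisano, Geramita and Gimigliano [CGG]. For general $n$ and $k$, Abo, Ottaviani and Peterson [AOP] obtained the expected dimension outside a window of $n-1$ values of $s$ near $N/D$. Gesmundo [Ge] treated $k=4$, $n\le11$, up to two cases.

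For other formats, exact results were known for special families [St, Li, AOP]. The range $s<N/D$, $N\le15000$ was settled by computer [COV].

The Grassmannian conjecture was known for $s\le12$ [Bo]. The Chow conjecture was known for $n\le2$ [Ab], and for $n=3$ or $d=3$ [TV].

The best general result is due to Taveira Blomenhofer and Casarotti [BC]. For an invariant variety in an irreducible representation, $\sigma_s$ has the expected dimension when $|s-N/D|\ge D$. This never includes the critical values.

### New results

**Theorem A.** For all $n\ge2$, $k\ge3$ and $s\ge1$,
$$\dim\sigma_s\big((\mathbb P^{n-1})^k\big)=\min\{s(k(n-1)+1),\,n^k\}-1,$$
except in the known defective cases $(n,k,s)=(3,3,4)$ and $(2,4,3)$. Thus the generic rank in $(\mathbb C^n)^{\otimes k}$ is
$$\left\lceil \frac{n^k}{k(n-1)+1}\right\rceil,$$
except that it is $5$ when $n=k=3$.

**Theorem B.** If $2\le a\le b\le c$ and $a\sqrt b\ge5(a+b+c-2)$, then the Segre variety of format $(a,b,c)$ is nondefective.

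**Theorem C.** The following varieties are nondefective:

1. Segre varieties with at least four factors and $2N\ge(3D+1)^3$;
2. $\mathrm{Gr}(k,n)$ with $4\le k\le n/2$ and $2\binom nk\ge(3k(n-k)+4)^3$;
3. $\mathrm{Ch}_{d,n}$ with $d,n\ge4$ and $2\binom{n+d}d\ge(2nd+3)^3$.

**Corollary D.**

1. For each $k\ge3$, the proportion of nondefective formats in $\{2,\dots,M\}^k$ tends to $1$ as $M\to\infty$.
2. $\mathrm{Gr}(k,n)$ is nondefective whenever $16\le k\le n/2$, and for all but finitely many pairs with $4\le k\le n/2$.
3. $\mathrm{Ch}_{d,n}$ is nondefective for all but finitely many pairs with $d\ge3$.

Theorem A settles the problem for equal dimensions. The three conjectures are not proved in full: the other tensor formats, the family $\mathrm{Gr}(3,n)$, and the finitely many leftover cases are not treated here.

### Method

Sturmfels and Sullivant [SS, Theorems 4.1 and 5.4] bound a secant variety from below by degenerating first and taking the join afterwards. A dimension problem then becomes a packing problem; see also Draisma [Dr]. Their packings of coordinate simplices usually leave gaps.

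We choose degenerations in which part of the limit consists of *freely movable vectors*. The rigid part then needs only an approximate packing, and the free vectors fill the gaps exactly.

## 2. Preliminaries

Write $T_x\subset V$ for the affine tangent space at a smooth point $x$. Let $\tau(s)$ be the dimension of the sum of $s$ general tangent spaces. By Terracini's lemma, $\tau(s)=\dim\sigma_s(X)+1$. Subspaces are *independent* if their sum is direct. Independence is an open condition, so it may be checked after specialization.

The next lemma is the tangent space form of the principle of [SS].

**Lemma 1.** Let $x_1(\varepsilon),\dots,x_s(\varepsilon)$ be smooth points of $X$, and let $g_\varepsilon\in GL(V)$, for small $\varepsilon\ne0$. If $W$ is spanned by limits, as $\varepsilon\to0$, of vectors in $g_\varepsilon\sum_iT_{x_i(\varepsilon)}$, then $\tau(s)\ge\dim W$.

*Proof.* Vectors with independent limits are independent for small $\varepsilon$, and $\dim\sum_i T_{x_i(\varepsilon)}\le\tau(s)$. ∎

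We use two elementary facts.

* **General points.** Adding a general point of an irreducible variety $Y$ to a subspace raises its dimension, unless the subspace contains the span of $Y$.
* **Concavity.** If $\dim\sum_{i\in I}E_i$ depends only on $|I|$, then it is a concave function of $|I|$, by submodularity.

We also use these published results.

* **(L)** [Li, St] The format $(n,n,n)$ is nondefective for $n\ne3$. For $n=3$, only $s=4$ is defective.
* **(Q)** [CGG] For $(\mathbb P^1)^k$ with $k\ge3$, only $(k,s)=(4,3)$ is defective.
* **(S)** If $sD<N$, then $s$ general tangent spaces are independent for the following formats: $(n,n,n,n)$ with $3\le n\le10$; five or six factors of size $3$; $(n-1,n,n)$ with $7\le n\le14$; and $(7,9,9)$.

Statement (S) is a special case of the computer-assisted identifiability theorem [COV, Theorem 1.1].

## 3. Proof of Theorem A

By (L) and (Q), we may assume $n\ge3$ and $k\ge4$. We use induction on $k$.

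Write $V=B\otimes A\otimes U$, with $A=B=\mathbb C^n$ and $U=(\mathbb C^n)^{\otimes(k-2)}$. Let $Z\subset\mathbb P(U)$ be the Segre variety and let $Y=\mathbb P(A)\times Z$. Put
$$u=n^{k-2},\qquad m=\dim Z=(k-2)(n-1),\qquad \mu=\dim Y=(k-1)(n-1).$$
Then $D=\mu+n=m+2n-1$. Fix a critical value $s=nd+r$, with $0\le r<n$.

### 3.1. Slices

A basis $b_1,\dots,b_n$ of $B$ splits $V$ into $n$ *slices* $b_l\otimes A\otimes U$, each of dimension $nu$. We have
$$T_{b_l\otimes y}=B\otimes y+b_l\otimes T_yY.$$
So this point contributes a tangent space of $Y$ to slice $l$, and the point $y$ to every other slice. This is the splitting used in [AOP].

Put $d+1$ points in each of $r$ *heavy* slices, and $d$ points in each of the other, *light*, slices. The *load* of a slice is the sum of the dimensions contributed to it. It equals $\lambda=s+\mu d$ for a light slice and $\lambda+\mu$ for a heavy slice. The loads sum to $sD$.

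Call the loads *balanced* if they are all at most $nu$ or all at least $nu$. If the tangent spaces in a slice are independent, its general points bring its span to dimension $\min(\text{load},nu)$. If this holds in every slice and the loads are balanced, then $\tau(s)=\min(sD,N)$.

This proves the case $r=0$. Indeed $s\ge k$, so
$$nd(\mu+1)=sD-s(n-1)\le N+(D-1)-k(n-1)=N.$$
By induction, $d$ general tangent spaces of $Y$ are therefore independent. When $Y$ has format $(3,3,3)$ we have $d=3$, so the exception does not arise.

From now on $r\ge1$. Since $|s-N/D|<1$, we have $d=\lfloor nu/D\rfloor$.

### 3.2. Moving load between slices

Choose a decomposition $A=A_0\oplus A'$ with $\dim A_0=a$. Put $Y_0=\mathbb P(A_0)\times Z$ and $Y'=\mathbb P(A')\times Z$. Let $\pi:A\otimes U\to A_0\otimes U$ be the projection.

Among the $d+1$ points of each heavy slice $h$, designate $t\ge1$ *anchors* and $e_h$ *movers*, with $t+e_h\le d+1$. Assign each mover to a light slice, and let $f_l$ be the number assigned to slice $l$. The *adjusted loads* are $\lambda+\mu-ae_h$ and $\lambda+af_l$.

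Define subspaces of $A\otimes U$ as follows, with all points general.

* $H_h$ is the sum of $t$ tangent spaces of $Y$, of $d+1-t-e_h$ tangent spaces of $Y$ at points of $Y'$, and of $e_h$ tangent spaces of $Y'$.
* $L_l$ is the sum of $d$ tangent spaces of $Y$, of $rt$ points of $Y_0$, and of $f_l$ spaces $(A_0+\mathbb C\alpha')\otimes z$ with $\alpha'\in A'$, $z\in Z$.

**Lemma 2.** Suppose that the adjusted loads are balanced, and that for all $h$ and $l$:

* (I) the sums defining $H_h$ and $L_l$ are direct;
* (II) $\pi(L_l)=A_0\otimes U$, and $\pi(H_h)$ has codimension at most $(r-1)t$.

Then $\tau(s)=\min(sD,N)$.

*Proof.* Let $g_\varepsilon$ multiply $b_l\otimes A_0\otimes U$ by $\varepsilon^{-2}$ for every light $l$. Let it fix $B\otimes A'\otimes U$ and the heavy slices. For each of the $s$ points, choose its own general $\alpha_0\in A_0$, $\alpha'\in A'$ and $z\in Z$. We specify the points and compute the limits of the spaces $g_\varepsilon T_x$.

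* A point of a light slice $l$ is $b_l\otimes(\varepsilon^2\alpha_0+\alpha')\otimes z$. It contributes the tangent space of $Y$ at $(\alpha_0+\alpha')\otimes z$ to slice $l$. It contributes that point to the other light slices, and $\alpha'\otimes z$ to the heavy slices.
* An anchor is $b_h\otimes(\alpha_0+\alpha')\otimes z$. It contributes a general tangent space of $Y$ to slice $h$, a general point of $Y$ to the other heavy slices, and $\alpha_0\otimes z$ to the light slices.
* A mover from $h$ to $l$ is $(b_h+\varepsilon b_l)\otimes y$, where $y=\alpha'\otimes z$. Its tangent space is
$$B\otimes y+(b_h+\varepsilon b_l)\otimes T_yY'+(b_h+\varepsilon b_l)\otimes A_0\otimes z.$$
After applying $g_\varepsilon$, this tends to $B\otimes y+b_h\otimes T_yY'+b_l\otimes A_0\otimes z$.
* Each remaining point of a heavy slice is $b_h\otimes\alpha'\otimes z$. Its tangent space is fixed by $g_\varepsilon$.

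All these limits are direct sums over the slices, and the loads are the adjusted loads.

Slice $h$ contains $H_h$, then $(r-1)t$ general points of $Y$, and otherwise general points of $Y'$. Slice $l$ contains $L_l$ and general points of $Y$ and of $Y'$. Within each slice, the parameters of the additional points are independent of one another and of those defining $H_h$ or $L_l$.

Add the points of $Y$ first. Each raises the dimension unless the slice is full. By (II), the span then surjects onto $A_0\otimes U$. Each point of $Y'$ now raises the dimension until the span contains $A'\otimes U$, and at that moment the slice is full.

By (I), each slice therefore has span of dimension $\min(\text{adjusted load},nu)$. Lemma 1 finishes the proof. ∎

For $a=1$ there is a convenient test.

**Lemma 3.** Let $a=1$, and suppose $e_h\le e$ and $f_l\le f\le\mu$ for all $h,l$. Conditions (I) and (II) hold if, for some $0\le p\le\min(t,d)$:

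1. $t+e\le d+1$;
2. $d$ general tangent spaces of $Z$ span $U$, and $t$ of them span a subspace of codimension at most $(r-1)t+(d+1-t-e)$;
3. $p$ general tangent spaces of $Z$ are independent, and $pm+d+rt+f\le u$;
4. $d+1-p$ general tangent spaces of $Y'$ and $p$ general fibres $A'\otimes z$ are independent.

*Proof.* Under $\pi$, a general tangent space of $Y$ maps onto $T_zZ$. A tangent space of $Y$ at a point of $Y'$ maps onto $\mathbb Cz$. So condition 2 gives (II).

For (I), consider the general points of tangency on $Y$ in $H_h$ or $L_l$. Specialize $p$ of them to $Y_0$ and the others to $Y'$. The tangent spaces become $(A_0\otimes T_zZ)\oplus(A'\otimes z)$ and $(A_0\otimes z)\oplus T_yY'$, respectively. We can now check $A_0\otimes U$ and $A'\otimes U$ separately.

In $A_0\otimes U$ we have $p$ general tangent spaces of $Z$ and at most $d-p+rt+f$ general points. They are independent by condition 3.

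In $A'\otimes U$, the space $H_h$ gives the configuration in condition 4. The space $L_l$ gives the same configuration with one tangent space, of dimension $\mu$, replaced by $f_l\le\mu$ general points. Both are independent. ∎

With $a=1$, we can choose the numbers of movers so that every adjusted load is the floor or ceiling of $sD/n=\lambda+\mu r/n$. These loads are balanced, and
$$e_h\le(k-1)(n-r)\le\mu,\qquad f_l\le(k-1)r\le\mu.\tag{1}$$
We make this choice unless stated otherwise.

### 3.3. Five or more factors

First suppose $(n,k)\notin\{(3,5),(3,6),(4,5)\}$. Then $Z$ is nondefective by induction. Take $t=\lceil u/(m+1)\rceil$ and $e=f=\mu$. We claim that
$$d-t\ge\max\{n(k-2)+k-1,\ \mu-1\}.\tag{2}$$
Since $m\ge6$ and $D\le1.1\,k(n-1)$,
$$d-t>\frac{(n-1)(m-1)}{D(m+1)}\,u-2>\frac{5u}{8k}-2.$$
So (2) holds if $5n^{k-2}\ge8k^2(n+1)$. This inequality holds for $(n,k)=(7,5),(5,6),(4,7),(3,8)$, and it persists when $n$ or $k$ increases. The remaining pairs are $(5,5),(6,5),(4,6),(3,7)$. They have $(d,t)=(29,10),(49,14),(53,20),(48,23)$, which satisfy (2).

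Conditions 1 and 2 of Lemma 3 follow from (2). Set
$$p=\left\lfloor\frac{u-d-rt-\mu}m\right\rfloor,\qquad w=\left\lfloor\frac{u-d-1}m\right\rfloor.$$
Using (2), $d\le3u/11$, $m+1\ge3n-2$ and $u\ge9n$, we get
$$d+rt+\mu\le2d+(n-2)t+1\le\tfrac6{11}u+\tfrac13u+n-1\le u.$$
Hence $p\ge0$. Since $d\ge u/(m+1)$, we also have $p\le w\le u/(m+1)\le t$. So $w$ general tangent spaces of $Z$ are independent, and condition 3 holds.

Next, $nu\ge Dd$ gives
$$m\big(p+(n-1)w\big)\ge n(u-d)-rt-\mu-nm+1\ge md+1+(n-1)\big(d-t-(k-1)-n(k-2)\big).$$
By (2), this implies $(n-1)w\ge d+1-p$.

For condition 4, specialize the $A'$-components of the $d+1-p$ points to basis vectors, using each at most $w$ times. The configuration splits over $n-1$ copies of $U$. Each copy contains at most $w$ general tangent spaces of $Z$, together with general points. Their dimensions total at most $wm+d+1\le u$, so they are independent.

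Now consider the three excluded pairs. The critical values $s=64$ for $(4,5)$ and $s=57$ for $(3,6)$ have $r=0$. The values $s=56$ for $(3,6)$ and $s=22$ for $(3,5)$ follow from (S).

This leaves $(n,k,s)=(3,5,23)$, where $d=7$ and $r=2$. Take $e_h=e=1$ and $f_l=f=2$. The adjusted loads are $86,86,81$, all at least $nu=81$. Apply Lemma 3 with $t=3$ and $p=2$. By (L), three tangent spaces of $Z$ have codimension $6\le7$, and seven span $U$. Condition 3 reads $27\le27$. Condition 4 follows as above with $w=3$.

### 3.4. Four factors

Now $Z$ is the variety of rank-one $n\times n$ matrices. For $t\le n$, the sum of $t$ general tangent spaces of $Z$ has codimension $(n-t)^2$. Also
$$\lfloor n^2/4\rfloor\le d=\left\lfloor\frac{n^3}{4n-3}\right\rfloor\le\frac{n^2+n}4.$$

Take $p=0$ and suppose $n\ge7$, so that $d\ge n$. Condition 4 asks for $d+1$ independent tangent spaces in format $(n-1,n,n)$.

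For $n\le14$ this follows from (S), because $d+1<n^2/3$. For $n\ge15$ we have $d+1\le(n-1)^2/3$, so (L) gives independence in format $(n-1,n-1,n-1)$. Independence persists when a factor is enlarged: the new directions are a new basis vector tensored with the products of the other two components, and these products were already independent.

By (1), it remains to find $1\le t\le n$ such that, with $e=3(n-r)$,
$$t+e\le d+1,\qquad (n-t)^2\le(r-1)t+(d+1-t-e),\qquad d+rt+3r\le n^2.\tag{3}$$

For $n\ge15$, take $t=n-\lfloor r/2\rfloor$. Then $t+e\le4n-3\le d+1$ and $\lfloor r/2\rfloor^2\le(r-1)t$. Moreover,
$$d+rt+3r\le\frac{n^2+n}4+\frac{(n-1)(n+2)}2+3(n-1)\le n^2.$$

The following choices also satisfy (3), for both critical values.

| $n$ | $s$ | $d$ | $r$ | $t$ |
|---|---|---|---|---|
| 7 | 96, 97 | 13 | 5, 6 | 3 |
| 8 | 141, 142 | 17 | 5, 6 | 4 |
| 11 | 357, 358 | 32 | 5, 6 | 7 |
| 12 | 460, 461 | 38 | 4, 5 | 7 |
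| 13 | 582, 583 | 44 | 10, 11 | 7 |
| 14 | 724, 725 | 51 | 10, 11 | 7 |

For $n\in\{3,4,5,6,9,10\}$, statement (S) leaves only $s=\lceil N/D\rceil$. For $n=3$ and $n=4$ this value has $r=0$. For $n=10$ we have $s=271$ and $\lambda=1000=nu$. The original loads are then balanced, and $28$ tangent spaces of $Y$ are independent by (L), so §3.1 applies.

For the last three cases we use Lemma 2 with $a=2$.

| $n$ | $s$ | $d$ | $r$ | $t$ | $e_h$ | $f_l$ | adjusted loads |
|---|---|---|---|---|---|---|---|
| 5 | 37 | 7 | 2 | 5 | 3 | 2 | 127, 125 |
| 6 | 62 | 10 | 2 | 7 | 4 | 2 | 219, 216 |
| 9 | 199 | 22 | 1 | 9 | 8 | 1 | 735, 729 |

All adjusted loads are at least $n^3$. A general pencil of $n\times n$ matrices is diagonalizable, so $n$ general tangent spaces of $Y_0$ span $A_0\otimes U$. Since $t,d\ge n$, condition (II) holds. We check (I).

*The case $n=9$.* Specialize all points of tangency to $Y'$. In $A'\otimes U$, the summands lie in $23$ distinct general tangent spaces for the format $(7,9,9)$. These are independent by (S). In $A_0\otimes U$, the summands lie in at most $32\le81$ distinct general fibres $A_0\otimes z$, which are independent.

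*The cases $n=5,6$.* Here $t+e_h=d+1$ and $e_h=\dim A'$. Up to $GL(A)$, the points defining $H_h$ are therefore $d+1$ general points of $Y$. So $H_h$ is direct by (L).

For $L_l$, enlarge the two spaces $(A_0+\mathbb C\alpha')\otimes z$ to fibres $A\otimes z$. These fibres and the $d$ tangent spaces lie in $d+2$ general tangent spaces, so they are independent by (L). Their sum $\Sigma$ has codimension $24$ for $n=5$ and $44$ for $n=6$.

By $GL(A)$-equivariance, we may take $A_0$ general relative to $\Sigma$. Apply concavity to the spaces $\alpha_i\otimes U$ modulo $\Sigma$, for a general basis $(\alpha_i)$ of $A$. It shows that the image of $A_0\otimes U$ has dimension at least $\frac2n\operatorname{codim}\Sigma$, hence at least $10$ and $15$ respectively. So the $rt=10$, respectively $14$, general points of $Y_0$ are independent modulo $\Sigma$.

This proves Theorem A. ∎

## 4. Proof of Theorem B

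Let $V=A\otimes B\otimes C$, with factors of dimensions $a,b,c$. Put $\mu=a+b-2$, so that $D=\mu+c$, and put $x=ab/D\ge5\sqrt b$.

From $D\ge a+2b-2$ we get $3x\le b+1$ and $2x\le a$. Hence $\sqrt b>14$, and
$$a-2x=\frac{x(D-2b)}b\ge\frac{x(2x-2)}b\ge2.$$
Fix a critical value $s$. Index a basis $(e_l)$ of $C$, and the slices $A\otimes B\otimes e_l$, by $l\in\mathbb Z/c$.

**Target loads.** Divide the $s$ indices into sets $S_l$ of sizes
$$d_l=\lfloor ls/c\rfloor-\lfloor(l-1)s/c\rfloor\in\{\lfloor x\rfloor,\lceil x\rceil\}.$$
In particular $d_l\le a/2$. Define
$$\kappa_l=d_l(d_l-1),\qquad \theta_l=\lfloor\mu ls/c\rfloor-\mu\lfloor ls/c\rfloor,\qquad g_l=\max_j(\kappa_j+\theta_j)-\kappa_l-\theta_l.$$
Then $0\le g_l\le\mu+2x\le3b$. Put
$$\lambda_l=s+\mu d_l-\kappa_l-g_l+\kappa_{l-1}+g_{l-1}.\tag{4}$$
This equals $s+\lfloor\mu ls/c\rfloor-\lfloor\mu(l-1)s/c\rfloor$. So each $\lambda_l$ is the floor or ceiling of $sD/c$, and $\sum_l\lambda_l=sD$. By Lemma 1, it suffices to produce limit vectors spanning dimension $\min(\lambda_l,ab)$ in each slice $l$.

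**The degeneration.** Write $g_l=2h_l+\delta_l$ with $\delta_l\in\{0,1\}$. By Gauss's theorem on triangular numbers, $h_l=\sum_{i=1}^3\binom{t_i}2$ for some $t_i\ge1$. Since $\sum(t_i-1)^2\le3b$, we have $\sum t_i\le3\sqrt b+3$.

Partition $S_{l-1}$ into three *clusters* of sizes $t_1,t_2,t_3$ and further singleton parts. There are at least three further singletons, since $d_{l-1}\ge5\sqrt b-1$.

Whenever $\delta_l=1$, choose a *triple* of these singletons, $i_l,j_l\in S_l$ and $k_l\in S_{l+3}$. Choose the triples to be disjoint. Take $\alpha_i\in A$ and $\beta_i\in B$ general, subject only to
$$\alpha_{k_l}=\alpha_{i_l}+\alpha_{j_l}\quad\text{for each triple}.$$
On any index set containing no complete triple, the $\alpha_i$ are jointly general.

The points are $\alpha_i\otimes\beta_i\otimes\gamma_i$, where
$$\gamma_i=e_l+\varepsilon\xi_ie_{l+1}+\varepsilon^2\eta_ie_{l+2}\qquad(i\in S_l).$$
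Here the scalars $\eta_i$ are distinct, and $\xi_i=\xi_j$ exactly when $i$ and $j$ lie in the same part.

For distinct $i,j\in S_l$, the sum of the tangent spaces contains $\alpha_i\otimes\beta_j\otimes(\gamma_i-\gamma_j)$. For a triple $(i,j,k)$, it contains
$$\alpha_i\otimes\beta_k\otimes\gamma_i+\alpha_j\otimes\beta_k\otimes\gamma_j-\alpha_k\otimes\beta_k\otimes\gamma_i=\alpha_j\otimes\beta_k\otimes(\gamma_j-\gamma_i).$$

Let $A_l$ and $B_l$ be the spans of the $\alpha_i$ and the $\beta_i$ with $i\in S_l$. Rescaling and taking limits, we obtain in slice $l$:

1. the space $A_l\otimes B+A\otimes B_l$, of dimension $d_l(\mu+1)-\kappa_l$;
2. the $s-d_l-\delta_l$ vectors $\alpha_i\otimes\beta_i$ with $i\notin S_l$ and $i\ne k_l$;
3. the $\kappa_{l-1}-2h_l$ vectors $\alpha_i\otimes\beta_j$ with $i,j$ in different parts of $S_{l-1}$;
4. the $2h_{l-1}$ vectors $\alpha_i\otimes\beta_j$ with $i\ne j$ in the same cluster of $S_{l-2}$;
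5. the vector $\alpha_{j_{l-1}}\otimes\beta_{k_{l-1}}$, if $\delta_{l-1}=1$.

By (4), the total count is $\lambda_l$.

**Maximal rank.** Work modulo the first space, in $(A/A_l)\otimes(B/B_l)$. Let $J$ consist of $S_{l-1}$, the clusters of $S_{l-2}$, and $k_{l-1}$ if it is defined. The $\beta_j$ with $j\in S_l\cup J$ are independent, and their span has codimension at least
$$b-2(x+1)-3\sqrt b-4\ge2\sqrt b-7.\tag{5}$$

Fix $j\in J$, and consider the listed vectors with second factor $\beta_j$. The indices of their first factors, together with $S_l$, form a set of size at most $a$ containing no complete triple. So these first factors are independent in $A/A_l$. Hence all listed vectors with second index in $J$ are independent.

Next consider the remaining vectors of type 2 whose index belongs to a triple. Sort them into three classes by their position in the triple. Each class has at most $c$ members. Its union with $S_l$ contains no complete triple, because $k_l$ was omitted.

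Since $\dim A/A_l\ge a/2$, these vectors can be split into at most
$$3(2c/a+1)\le6b/x+3\le\tfrac65\sqrt b+3\le2\sqrt b-7$$
groups, each with first factors independent in $A/A_l$. By (5), we can specialize the second factors of each group to a separate new basis vector of $B$. All vectors considered so far are then independent. So they are also independent for general parameters.

The vectors that remain are general rank-one matrices with their own parameters. They bring the dimension to $\min(\lambda_l,ab)$. ∎

## 5. A general criterion, and the proof of Theorem C

Suppose that a connected algebraic group $G$ acts irreducibly on $V$ and preserves $X$.

**Definition.** A *pencil of order $t\ge2$* consists of smooth points $x_1,\dots,x_t\in X$ and a subspace $F^+\subset V$ with the following properties.

* The space $F=\sum_iT_{x_i}$ has dimension $tD-1$, and any $t-1$ of its summands are independent.
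* $F\subset F^+$ and $\dim F^+=tD+1$.
* For each $v\in F^+$, there are arcs $x_i(\varepsilon)\to x_i$ such that $v$ is a limit of vectors in $\sum_iT_{x_i(\varepsilon)}$.

**Theorem 4.** If $X$ has a pencil of order $t$ and $2N\ge(tD+1)^3$, then $X$ is nondefective.

The approximate packing comes from the stationarity argument of Ådlandsvik [Åd], Nenashev [Ne] and [BC]. We include its proof.

**Lemma 5.** Let $E\subset V$ have dimension $e>0$. Then $q$ general $G$-translates of $E$ are independent if $qe\le N-\binom e2$. They span $V$ if $qe\ge N+\binom e2$.

*Proof.* The $j$-th general translate raises the dimension by $r_j=e-\dim K$, where $K=E\cap\sum_{i<j}g_iE$. The sequence $r_j$ is nonincreasing, and it is positive until the sum is $V$.

Suppose $r_j=r_{j+1}<e$. Then $0\ne K=E\cap\sum_{i\le j}g_iE$, and the right side is symmetric in the $g_i$. So replacing any one $g_i$ by another general element leaves $K$ unchanged. Thus $K$ is constant.

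A general sum of $j-1$ translates therefore contains $K$, and likewise any given translate of $K$. By irreducibility this sum is $V$, so $r_j=0$.

Hence each of $1,\dots,e-1$ occurs at most once among the $r_j$. Both assertions follow. ∎

We also use Rado's theorem [Ra], in its defect form. For subspaces $E_1,\dots,E_q$, the largest dimension spanned by vectors $v_i\in E_i$ is
$$\min_{I\subset\{1,\dots,q\}}\Big(\dim\sum_{i\in I}E_i+q-|I|\Big).$$

*Proof of Theorem 4.* Put $h=tD$. Write a critical value as $s=tq+p$ with $0\le p<t$. Then $|qh-N|<h$. Since $2N>h^2(h+3)$, we get $q\ge h(h+3)/2$. Consequently
$$(q+1)(h-1)\le N-\binom{h-1}2,\qquad q(h+1)\ge N+\binom{h+1}2.$$

Take general $g_0,\dots,g_q\in G$. By Lemma 5 applied to $F$, the space
$$\Sigma=g_0(T_{x_1}+\dots+T_{x_p})+g_1F+\dots+g_qF$$
has dimension $sD-q$. By Lemma 5 applied to $F^+$, the images $E_i$ of $g_iF^+$, for $1\le i\le q$, span $V/\Sigma$.

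By generality and symmetry, $\dim\sum_{i\in I}E_i$ depends only on $|I|$. By concavity, the minimum in Rado's theorem is attained at $I=\emptyset$ or at $I=\{1,\dots,q\}$. It therefore equals $\min(q,\dim V/\Sigma)$.

So there are $v_i\in g_iF^+$ with
$$\dim\big(\Sigma+\langle v_1,\dots,v_q\rangle\big)=\min(sD,N).$$
Deform the $i$-th group of $t$ points along arcs that produce $v_i$, and apply Lemma 1. ∎

To prove Theorem C, it remains to construct pencils.

### Grassmannians

The inequality in Theorem C(2) excludes $(k,n)=(4,8),(4,9),(5,10)$, so $n\ge k+6$. Choose a basis of $\mathbb C^n$ containing
$$b_1,b_2,\quad e_1,\dots,e_{k-1},\quad f_1,f_2,f_3,\quad v_1,v_2.$$
Put $b_3=-b_1-b_2$ and $w=e_1\wedge\dots\wedge e_{k-1}$. For $i=1,2,3$, let $y_i$ be $w$ with $e_i$ replaced by $f_i$, and let $x_i=b_i\wedge y_i$.

Consider monomials in the basis vectors other than $b_1,b_2$. Call two of them *neighbours* if they differ in exactly one factor. Grade by degree in $b_1,b_2$. Then $T_{x_i}$ is spanned by:

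* in degree 0, the monomials obtained by adding one factor to $y_i$;
* in degree 1, the space $\langle b_1,b_2\rangle\wedge y_i$ and the vectors $b_i\wedge y$, for $y$ a neighbour of $y_i$;
* in degree 2, the vectors $b_1\wedge b_2\wedge y$, where $y$ is $y_i$ with one factor deleted.

Any two of the $y_i$ differ in two factors, and any two of the $b_i$ are independent. So a relation can arise only from a common neighbour of all three $y_i$. The only common neighbour is $w$. There is thus exactly one relation, $\sum_ib_i\wedge w=0$, and it involves all three spaces.

Replace $b_3$ by $b_3+\varepsilon v$, with $v\in\langle v_1,v_2\rangle$. The sum of the tangent spaces then contains $v\wedge w$. Every degree 0 monomial of $F$ contains some $f_i$, so the sum
$$F^+=F\oplus\big(\langle v_1,v_2\rangle\wedge w\big)$$
is direct. This is a pencil of order 3. Since $D=k(n-k)+1$, Theorem C(2) follows.

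### Segre varieties

Let $V=V_1\otimes\dots\otimes V_k$, with $V_1$ a largest factor. Take independent $b_1,b_2\in V_1$ and put $b_3=-b_1-b_2$. Let $w=e_2\otimes\dots\otimes e_k$ be a basis monomial. For $i=1,2,3$, obtain $y_i$ from $w$ by changing the basis vector in $V_{i+1}$, and let $x_i=b_i\otimes y_i$.

The space $T_{x_i}$ is spanned by $V_1\otimes y_i$ and the vectors $b_i\otimes y$, for $y$ a neighbour of $y_i$. As before, $\sum_i b_i\otimes w=0$ is the only relation.

If $\dim V_1\ge4$, perturbing $b_3$ gives $F^+=F\oplus(\langle v_1,v_2\rangle\otimes w)$, where $b_1,b_2,v_1,v_2$ are independent.

If $k\ge5$, let $w'$ be $w$ with $e_k$ replaced by another basis vector $f$. Replace the last factor of $x_i$ by $e_k+\varepsilon c_if$, for scalars $c_i$. The sum of the tangent spaces then contains $(\sum_i c_ib_i)\otimes w'$. Since $w'$ differs from each $y_i$ in two factors, we may take $F^+=F\oplus(\langle b_1,b_2\rangle\otimes w')$.

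The inequality in Theorem C(1) forces one of these two cases. So there is a pencil of order 3, and Theorem C(1) follows.

### Chow varieties

Let $S$ be the polynomial ring, and let $x,y,u,z,w$ be five of its variables. A product $f$ of pairwise nonproportional linear forms is a smooth point, with
$$T_f=\sum_{\ell\mid f}(f/\ell)S_1,\qquad D=nd+1.$$
Put $v=x+y-u$, and let $g$ be a product of $d-3$ general linear forms. Take
$$f_1=gxyz,\qquad f_2=guvw,\qquad I_1=(xy,xz,yz),\qquad I_2=(uv,uw,vw).$$

Suppose $p_i\in T_{f_i}$ and $g$ divides $p_1+p_2$. Reducing modulo a factor $\ell$ of $g$ gives $xyz\,m_1+uvw\,m_2\equiv0$, where $m_i$ is the linear form multiplying $f_i/\ell$ in $p_i$. The two cubics are coprime modulo $\ell$, so $m_1\equiv m_2\equiv0$. Hence $p_i\in g(I_i)_3$. It follows that
$$T_{f_1}\cap T_{f_2}=g(I_1\cap I_2)_3,\qquad F\cap gS_3=g(I_1+I_2)_3.\tag{6}$$

Both ideals are graded by the monomials in the variables other than $x,y,u$. In degree 3, their coefficient spaces in $P=\mathbb C[x,y,u]$ are as follows.

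| monomial | $I_1$ | $I_2$ |
|---|---|---|
| $1$ | $xyP_1$ | $uvP_1$ |
| $z$ | $(x,y)_2$ | $\langle uv\rangle$ |
| $w$ | $\langle xy\rangle$ | $(u,v)_2$ |
| any other variable | $\langle xy\rangle$ | $\langle uv\rangle$ |
| $zw$ | $\langle x,y\rangle$ | $\langle u,v\rangle$ |

For every other monomial, one of the two spaces is zero. Only the last row has a nonzero intersection. Thus $T_{f_1}\cap T_{f_2}=\langle g(x+y)zw\rangle$, and $\dim F=2D-1$.

Replace $v$ by $v+\varepsilon\ell$, with $\ell\in\langle z,w\rangle$. The sum of the tangent spaces then contains
$$g(u+v+\varepsilon\ell)zw-g(x+y)zw=\varepsilon\,g\ell zw.$$
By (6) and the inclusion $I_1+I_2\subset(x,y,u)$, the sum $F^+=F\oplus gzw\langle z,w\rangle$ is direct. This is a pencil of order 2, and Theorem C(3) follows. ∎

### Proof of Corollary D

For (1), fix $\eta>0$. For large $M$, every format with all sizes in $[\eta M,M]$ satisfies the hypothesis of Theorem B if $k=3$, and that of Theorem C(1) if $k\ge4$. Now let $\eta\to0$.

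For (2) and (3), consider the inequality
$$2\binom{p+q}p\ge(3pq+4)^3,\qquad 4\le p\le q.\tag{7}$$
It implies the relevant hypothesis of Theorem C, with $\{p,q\}=\{k,n-k\}$ or $\{p,q\}=\{d,n\}$.

If $p\le6$, the left side of (7) is at least $q^4/12$ and the right side is $O(q^3)$. If $p\ge7$, the left side is at least $2q^7/7!$ and the right side is $O(q^6)$. So (7) fails for only finitely many pairs. The Chow varieties with $n\le3$ or $d=3$ are nondefective by [Ab, TV], the case $n=1$ being trivial.

Finally, (7) holds at $p=q=16$. For $p,q\ge16$, increasing $q$ by one multiplies the left side by $1+p/(q+1)$. It multiplies the right side by at most $(1+1/q)^3$, which is smaller. By symmetry, (7) holds for all $p,q\ge16$. ∎

## References

[Ab] H. Abo, Varieties of completely decomposable forms and their secants, *J. Algebra* 403 (2014).

[AB] E. Arrondo, A. Bernardi, On the variety parametrizing completely decomposable polynomials, *J. Pure Appl. Algebra* 215 (2011).

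[Åd] B. Ådlandsvik, Varieties with an extremal number of degenerate higher secant varieties, *J. Reine Angew. Math.* 392 (1988).

[AH] J. Alexander, A. Hirschowitz, Polynomial interpolation in several variables, *J. Algebraic Geom.* 4 (1995).

[AOP] H. Abo, G. Ottaviani, C. Peterson, Induction for secant varieties of Segre varieties, *Trans. Amer. Math. Soc.* 361 (2009).

[BC] A. Taveira Blomenhofer, A. Casarotti, Nondefectivity of invariant secant varieties, arXiv:2312.12335.

[BDG] K. Baur, J. Draisma, W. de Graaf, Secant dimensions of minimal orbits: computations and conjectures, *Experiment. Math.* 16 (2007).

[Bo] A. Boralevi, A note on secants of Grassmannians, *Rend. Istit. Mat. Univ. Trieste* 45 (2013).

[CGG] M. V. Catalisano, A. V. Geramita, A. Gimigliano, Secant varieties of $\mathbb P^1\times\cdots\times\mathbb P^1$ ($n$-times) are not defective for $n\ge5$, *J. Algebraic Geom.* 20 (2011).

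[COV] L. Chiantini, G. Ottaviani, N. Vannieuwenhoven, An algorithm for generic and low-rank specific identifiability of complex tensors, *SIAM J. Matrix Anal. Appl.* 35 (2014).

[Dr] J. Draisma, A tropical approach to secant dimensions, *J. Pure Appl. Algebra* 212 (2008).

[Ge] F. Gesmundo, An asymptotic bound for secant varieties of Segre varieties, arXiv:1209.1732.

[Li] T. Lickteig, Typical tensorial rank, *Linear Algebra Appl.* 69 (1985).

[Ne] G. Nenashev, A note on Fröberg's conjecture for forms of equal degrees, *C. R. Math.* 355 (2017).

[Ra] R. Rado, A theorem on independence relations, *Quart. J. Math.* 13 (1942).

[SS] B. Sturmfels, S. Sullivant, Combinatorial secant varieties, arXiv:math/0506223.

[St] V. Strassen, Rank and optimal computation of generic tensors, *Linear Algebra Appl.* 52/53 (1983).

[TV] D. A. Torrance, N. Vannieuwenhoven, All secant varieties of the Chow variety are nondefective for cubics and quaternary forms, *Trans. Amer. Math. Soc.* 374 (2021).
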